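\documentclass[11pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\leqs{\lesssim}
\def\geqs{\gtrsim}
\def\eqs{\eqsim}
\def\cc{\mathbb{C}}
\def\bb{\mathbb{B}}
\def\eps{\varepsilon}
\newcommand{\hp}[1]{\mathcal{H}^{#1}}
\newcommand{\ch}[1]{\mathcal{H}^{#1}(D)}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Finite factorization of Hardy spaces]{Finite factorization of Hardy spaces on convex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a convex domain of finite type in $\cc^n$, and in particular on the ball, every function of $\hp p$ is a sum of $2n+4$ products of a function of $\hp{p_1}$ by a function of $\hp{p_2}$, where $\frac1p=\frac1{p_1}+\frac1{p_2}$. The linear growth in $n$ cannot be avoided.
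\end{abstract}
\maketitle

\section{Introduction and main result}

Let $D\subset\cc^n$ be a bounded domain with smooth boundary $bD$. For $0<p<+\infty$, a holomorphic function $f$ belongs to the Hardy space $\ch p$ when the integrals of $|f|^p$ over the hypersurfaces $\{\mathrm{dist}(\cdot,bD)=\delta\}$ remain bounded for small $\delta$. Their supremum is $\|f\|^p_{\ch p}$. Given finite positive exponents with
\begin{equation}\label{exponents}
\frac1p=\frac1{p_1}+\frac1{p_2},
\end{equation}
the factorization problem consists in writing any $f\in\ch p$ as
\[
f=\sum_{k} g_kh_k,\qquad g_k\in\ch{p_1},\quad h_k\in\ch{p_2}.
\]

In the unit disc one product is enough, by F.~Riesz's theorem. Gowda \cite{Gow} showed that this fails in the ball $\bb_n$ of $\cc^n$, $n\geq2$. On the other hand, Coifman, Rochberg and Weiss \cite{CRW} proved that every function of $\hp1(\bb_n)$ is the sum of an infinite series of products of $\hp2$ functions. Such weak factorizations, with $p\leq1$, were then obtained by Garnett and Latter \cite{GL} in the ball, by Krantz and Li \cite{KL} in strictly pseudoconvex domains, and by Bonami, Peloso and Symesak \cite{BPS} and Grellier and Peloso \cite{GP} in convex domains of finite type. Pau and Zhao \cite{PZ} reached $p>1$ for the Bergman spaces of the ball.

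All these theorems use infinitely many products. The question whether finitely many suffice goes back to the first of these works (see \cite{Gow} and the open problems in \cite[Chapter 19]{Rud}). To our knowledge it has remained open, even for $\hp1(\bb_2)$. We answer it for all exponents.

\begin{theorem}\label{main}
Let $D\subset\cc^n$, $n\geq2$, be a smoothly bounded convex domain of finite type and let $p,p_1,p_2\in\,]0,+\infty[$ satisfy \eqref{exponents}. Every $f\in\ch p$ can be written
\[
f=\sum_{k=1}^{2n+4}g_kh_k\qquad\text{with}\qquad \sum_{k=1}^{2n+4}\|g_k\|_{\ch{p_1}}\|h_k\|_{\ch{p_2}}\leq C\|f\|_{\ch p},
\]
where $C$ depends only on $D$, $p_1$ and $p_2$.
\end{theorem}

For $p>1$ we know of no earlier statement for Hardy spaces, even with series. We do not determine the least possible number of products, but its order of growth is the one given above.

\begin{theorem}\label{lower}
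There exists $f\in\hp1(\bb_n)$ which is not a sum of fewer than $\frac{n-2}4$ products of two functions of $\hp2(\bb_n)$.
\end{theorem}

We write $x\cdot y=\sum x_ky_k$ and $\langle x,y\rangle=x\cdot\overline y$, and we regard $g\cdot h=f$ as an $\hp p$-Corona Problem whose generators $g_k$ are unbounded and unknown. For two given bounded generators, the Corona Problem was solved by Amar \cite{Amar} in the ball, by Andersson and Carlsson \cite{AC} in strictly pseudoconvex domains and by Alexandre \cite{Ale} in convex domains of finite type (see \cite{Xing} for recent progress on pseudoconvex domains). We take from \cite{Ale} the use of the Bergman metric at a dilated point in place of McNeal's extremal bases. We also use two algebraic operations which resemble those of Wolff's scheme :
\begin{align}
h&\longmapsto h+f\gamma, &&\text{where } g\cdot\gamma=1 \text{ and $\gamma$ is not holomorphic},\label{op1}\\
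h&\longmapsto h+Tg, &&\text{where $T$ is an antisymmetric matrix}.\label{op2}
\end{align}
The first one adds $f$ to $g\cdot h$ and the second one leaves $g\cdot h$ unchanged. In the Corona Problem, $T$ serves to restore holomorphy. Here $T$ is holomorphic, and we apply \eqref{op2} alternately to $g$ and to $h$ in order to make them large where $f$ is large, without altering their product.

We work scale by scale. At each stage we enlarge $g$, then $h$, and then we divide a piece of $f$ by $g$. This piece oscillates much faster than $g$, so that a holomorphic version of \eqref{op1} produces only a small error. The division can thus be performed at only half of the scales, and we use two pairs $(g,h)$, each with $n+2$ components. This gives the following approximate factorization, in which $\mathcal O(D)$ is the Fr\'echet space of holomorphic functions on $D$.

\begin{theorem}\label{approx}
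Under the hypotheses of Theorem \ref{main}, let $f\in\ch p$. There exist a nonempty compact convex set $\mathcal C\subset\mathcal O(D)$ and a continuous map $E:\mathcal C\to\mathcal C$ with the following property. For each $\varphi\in\mathcal C$ there are holomorphic maps $g,h:D\to\cc^{2n+4}$ such that
\[
g\cdot h=f+\varphi-E(\varphi)\qquad\text{and}\qquad\|g\|_{\ch{p_1}}\|h\|_{\ch{p_2}}\leq C(D,p_1,p_2)\,\|f\|_{\ch p}.
\]
\end{theorem}

By the Schauder--Tychonoff theorem $E$ has a fixed point, and Theorem \ref{main} follows.

Other ingredients also have a history. Adding increments almost orthogonal to the current value of a map is the device of Uchiyama \cite{Uch} and of L{\o}w \cite{Low}. Sums of peak functions which are large on the whole boundary come from Ryll and Wojtaszczyk \cite{RW} and Aleksandrov \cite{Alek}, and Lemma \ref{peaksum} is an easy relative of Donaldson's quantitative transversality \cite{Don}. Sharing the scales between two functions is an idea of Ramey and Ullrich \cite{RU}. The proof of Theorem \ref{lower} imitates the bound on the strength of a polynomial by the codimension of its singular locus (see \cite{AH}).

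\medskip
Section \ref{notation} gathers the geometry of $D$ and the known results that we use. In Section \ref{molecules} we construct the holomorphic functions from which $g$ and $h$ are assembled. In Section \ref{sizes} we deduce from $f$ the sizes that $g$ and $h$ should have. Theorem \ref{approx} is proved in Section \ref{construction} and Theorem \ref{lower} in Section \ref{S-lower}.

\section{Notations}\label{notation}

We write $X\leqs Y$ for $X\leq CY$ with $C$ depending only on $D$ and the exponents, and $X\eqs Y$ for a two-sided estimate. We assume that $0\in D$, we call $m$ the type of $D$ and $\sigma$ the area measure of $bD$. For $t\in[0,1]$ and $\xi\in bD$, the pair $(t,\xi)$ stands for the point $(1-t)\xi$. Throughout the paper
\[
z=(t,\xi)\in\overline D\qquad\text{and}\qquad a=(s,\eta)\in D .
\]
A function of $(t,\xi)$ may take several values at the origin, which is harmless.

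Let $\|\cdot\|_a$ be the Bergman metric at $a$ (we use the same symbol for the dual norm) and $\nu$ its volume measure. Let $D^\circ$ be the compact set of complex linear forms $\ell$ such that $\Re\ell\leq1$ on $D$. Then $t=\min_{\ell\in D^\circ}(1-\Re\ell(z))$. By \cite[Theorem 12]{NPZ}, $1/\|v\|_a$ is comparable to the largest $R$ such that $a+\lambda v\in D$ for $|\lambda|<R$. In other words
\begin{equation}\label{bergman}
\|v\|_a\eqs\max_{\ell\in D^\circ}\frac{|\ell(v)|}{1-\Re\ell(a)}.
\end{equation}
Thus $|v|\leqs\|v\|_a\leqs|v|/s$ and $|\ell(z)-\ell(a)|\leqs\|z-a\|_a(1-\Re\ell(a))$, which gives for $z\in D$
\begin{equation}\label{temper}
\|v\|_a\leqs(1+\|z-a\|_a)\|v\|_z,\qquad t\leqs(1+\|z-a\|_a)\,s.
\end{equation}
For the same reason, if $\|z-a\|_a$ is less than a small constant, then $z\in D$, $\|\cdot\|_z\eqs\|\cdot\|_a$ and $\frac s2\leq t\leq2s$.

As in \cite[Section 3]{Ale}, the unit ball of $\|\cdot\|_a$ centered at $\eta$ is comparable to McNeal's polydisc of center $\eta$ and radius $s$. When $s$ is multiplied by $\lambda\geq1$, this polydisc is dilated in each direction by a factor between $c\lambda^{1/m}$ and $C\lambda$. The standard properties of McNeal's pseudodistance $\rho$ on $bD$ (see \cite{McN,BCD}) therefore read as follows, $B(\eta,s)\subset bD$ being the ball for $\rho$.

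\begin{proposition}\label{geometry}
$(bD,\rho,\sigma)$ is a space of homogeneous type and, with $x=\rho(\xi,\eta)/s$,
\[
\min(x,x^{\frac1m})\leqs\|\xi-\eta\|_a\leqs\max(x,x^{\frac1m}),\qquad \d\nu(a)\eqs\frac{\d s}s\,\frac{\d\sigma(\eta)}{\sigma(B(\eta,s))}\quad(s\leq\tfrac12).
\]
\end{proposition}

For $s>\frac12$ the upper bound for $\d\nu$ remains true, and in integrals we use only this bound. Note also that $\rho(\xi,\eta)\leqs|\xi-\eta|$. By \cite{MS}, after replacing $\rho$ by a comparable function, we may assume that $\rho^\alpha$ is a distance for some $\alpha\in\,]0,\frac1{2m}]$. We put
\[
q(a,z)=1+\frac{t+\rho(\xi,\eta)}s .
\]
The quasi-triangle inequality, \eqref{temper} and Proposition \ref{geometry} give
\begin{equation}\label{q}
q(a,z)\leqs q(a,b)\,q(b,z),\qquad q(a,z)^{\frac1m}\leqs1+\|z-a\|_a\leqs q(a,z).
\end{equation}

For each $s\in\,]0,1]$ we fix a maximal $s$-separated subset $Z_s$ of $bD$. By the doubling property there is $\kappa$ such that, for $\lambda\geq1$, $\sigma(B(\eta,\lambda s))\leqs\lambda^\kappa\sigma(B(\eta,s))$ and $\#(Z_s\cap B(\eta,\lambda s))\leqs\lambda^\kappa$, and such that
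\begin{equation}\label{sum}
\int_{bD}q(a,z)^{-\kappa}\frac{\d\sigma(\eta)}{\sigma(B(\eta,s))}+\sum_{\eta\in Z_s}q(a,z)^{-\kappa}\leqs1 .
\end{equation}
We set
\[
\theta=\frac p{p_1},\qquad p_0=\frac{\min(p,1)}2,\qquad A=1+\frac\kappa{p_0}.
\]

Let $\mathcal MF(\xi)$ be the supremum, over the balls $B\ni\xi$, of $\big(\frac1{\sigma(B)}\int_B|F|^{p_0}\d\sigma\big)^{1/p_0}$. For all $\xi,\eta\in bD$ and $s>0$,
\begin{equation}\label{peetre}
\Big(\frac1{\sigma(B(\eta,s))}\int_{B(\eta,s)}|F|^{p_0}\d\sigma\Big)^{\frac1{p_0}}\leqs\Big(1+\frac{\rho(\xi,\eta)}s\Big)^{A-1}\mathcal MF(\xi).
\end{equation}
The Fefferman--Stein inequality in spaces of homogeneous type \cite{GLY} states that
\begin{equation}\label{FS}
\Big\|\Big(\sum_k(\mathcal MF_k)^2\Big)^{\frac12}\Big\|_{L^p(bD)}\leqs\Big\|\Big(\sum_k|F_k|^2\Big)^{\frac12}\Big\|_{L^p(bD)} .
\end{equation}

Finally, let $\Gamma(\xi)=\{\zeta\in D,\ |\zeta-\xi|<C\,\mathrm{dist}(\zeta,bD)\}$, with $C$ so large that $\Gamma(\xi)$ contains a euclidean ball of radius $\eqs t$ around each point $(t,\xi)$. We put
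\[
\mathcal Nf(\xi)=\sup_{\Gamma(\xi)}|f|,\qquad \mathcal Af(\xi)^2=\int_{\Gamma(\xi)}|\nabla f|^2\,\mathrm{dist}(\cdot,bD)^{2-2n}\,\d V .
\]
By theorems of Stein \cite{Ste} and Dahlberg \cite{Dah}, every holomorphic $f$ satisfies
\begin{equation}\label{area}
\|f\|_{\ch p}\eqs\|\mathcal Nf\|_{L^p(bD)}\eqs|f(0)|+\|\mathcal Af\|_{L^p(bD)},\qquad0<p<+\infty.
\end{equation}

\section{The molecules $\phi_a$ and $\psi_a$}\label{molecules}

\begin{definition}
Functions $\psi_a\in\mathcal O(D)\cap C^1(\overline D)$, $a\in D$, are called {\em molecules of order $M$} if, uniformly in $a$,
\begin{align}
|\psi_a(z)|+s|\nabla\psi_a(z)|&\leqs q(a,z)^{-M},&&z\in\overline D,\label{M1}\\
|\psi_a(\xi)-\psi_a(\xi')|&\leqs\Big(\frac{\rho(\xi,\xi')}s\Big)^\alpha q(a,\xi)^{-M},&&\xi,\xi'\in bD,\ \rho(\xi,\xi')\leq s.\label{M2}
\end{align}
\end{definition}

In this section $M\geq2\kappa+1$ is arbitrary and the constants may depend on it. A sufficient condition for \eqref{M1} and \eqref{M2} is
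\begin{equation}\label{criterion}
|\psi_a(z)|+\|\d\psi_a(z)\|_a\leqs(1+\|z-a\|_a)^{-m(2M+1)}.
\end{equation}
Indeed, \eqref{M1} then follows from \eqref{q}, even with the exponent $2M+1$. So the left side of \eqref{M2} is $\leqs q(a,\xi)^{-2M-1}$. Since $D$ is convex, it is also
\[
\leqs\|\xi-\xi'\|_a\leqs q(a,\xi)\|\xi-\xi'\|_{(s,\xi)}\leqs q(a,\xi)\big(\rho(\xi,\xi')/s\big)^{\frac1m},
\]
and we take the geometric mean of these two bounds.

Among the forms $\ell/(1-\Re\ell(a))$, $\ell\in D^\circ$, choose $\ell_1,\dots,\ell_n$ whose determinant has maximal modulus. By Cramer's rule each of these forms is a combination of the $\ell_j$ with coefficients of modulus at most $1$, so $\|v\|_a\eqs\max_j|\ell_j(v)|$. Moreover $\Re\ell_j(z-a)\leq1$ on $\overline D$, so $|2-\ell_j(z-a)|\eqs1+|\ell_j(z-a)|$. Hence $G_a(z)=\prod_j(2-\ell_j(z-a))^{-1}$ is holomorphic near $\overline D$ and satisfies there
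\[
(1+\|z-a\|_a)^{-n}\leqs|G_a(z)|\leqs(1+\|z-a\|_a)^{-1}.
\]
Its derivatives of any order, measured with $\|\cdot\|_a$, are $\leqs|G_a|$. We call $\phi_a$ a fixed power of $G_a$, large enough for \eqref{criterion} to hold. The $\phi_a$ are molecules of order $M$ and $|\phi_a|\geqs1$ on $B(\eta,s)$.

\begin{lemma}\label{peaksum}
For each $s\in\,]0,1]$ there are vectors $y_\eta$, $\eta\in Z_s$, in the unit ball of $\cc^n$ such that $P_s=\sum_{\eta\in Z_s}\phi_{(s,\eta)}\,y_\eta$ satisfies $|P_s|\eqs1$ on $bD$, uniformly in $s$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{sum} for any choice of the $y_\eta$. Take them independent and uniformly distributed in the unit ball. Let $\lambda$ be large and $\delta=\lambda^{-\kappa-\frac12}$. For $\zeta\in Z_s$, let $P^\zeta$ be the part of the sum where $\rho(\eta,\zeta)\leq\lambda s$. By \eqref{sum}, $|P_s-P^\zeta|\leqs\lambda^{\kappa-M}\leq\lambda^{-\kappa-1}$ on $B(\zeta,s)$. These balls cover $bD$. So it suffices to avoid, for a large $\lambda$ independent of $s$, all the events
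\[
\mathcal E_\zeta=\{\,|P^\zeta|<\delta\text{ at some point of }B(\zeta,s)\,\}.
\]

Put $b=(s,\zeta)$. The ball $B(\zeta,s)$ lies in a convex set $\{z\in\overline D,\ \|z-b\|_b\leq C\}$. On this set $P^\zeta$ is Lipschitz for $\|\cdot\|_b$ with constant $\leqs1$, by \eqref{criterion}, \eqref{temper} and \eqref{sum}. The boundary of this convex set is the image of a sphere of radius $C$ under the nearest point projection, which is $1$-Lipschitz for the hermitian norm $\|\cdot\|_b$. Hence $B(\zeta,s)$ contains a $\delta$-net for $\|\cdot\|_b$ with $\leqs\delta^{1-2n}$ points. If $\mathcal E_\zeta$ occurs, then $|P^\zeta|\leqs\delta$ at a point of the net. At a given point this has probability $\leqs\delta^{2n}$, as we see by fixing all the vectors except $y_\zeta$. So $\mathcal E_\zeta$ has probability $\leqs\delta$.

Each $\mathcal E_\zeta$ shares variables with at most $d\leqs\lambda^\kappa$ other events. The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} asserts that, with positive probability, none of the events occurs, provided that each has probability at most $\frac1{3(d+1)}$. This holds when $\lambda$ is large.
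\end{proof}

For $f\in\mathcal O(D)$ we put
\[
c_f(a)=s\Big(f(a)+\sum_{j=1}^na_j\frac{\partial f}{\partial z_j}(a)\Big).
\]
The function $F=c_f/s$ is holomorphic and determines $f$ through
\begin{equation}\label{primitive}
f(z)=\int_0^1F(uz)\,\d u .
\end{equation}

\begin{lemma}\label{representation}
There are molecules $\psi_a$ of order $M$, depending continuously on $a$, such that $f=\int_Dc_f(a)\psi_a\,\d\nu(a)$ for every $f\in\mathcal O(D)$ for which $s^Mc_f$ is bounded.
\end{lemma}

\begin{proof}
The construction is close to that of Cumenge \cite{Cum}. The norms $\|\cdot\|_a$ vary slowly. So by \cite[Theorem 1.4.10]{Hor} there is a partition of unity $(\chi_i)$ on $D$, with bounded overlap, such that $\chi_i$ is supported in a small ball of $\|\cdot\|_{a_i}$ around a point $a_i$ and has uniformly bounded derivatives for this norm. We put
\[
\Psi(a,z)=\sum_i\chi_i(a)\frac{G_{a_i}(z)}{G_{a_i}(a)},\qquad Q_j(a,z)=\int_0^1\frac{\partial\Psi}{\partial z_j}\big(a,a+u(z-a)\big)\d u,
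\]
and $Q=\sum_jQ_j\,\d a_j$. Then $\Psi=1+\sum_jQ_j(z_j-a_j)$ and $|\Psi|\leqs(1+\|z-a\|_a)^{-1}\leqs s/t$. In linear coordinates which are orthonormal for the Bergman metric at $a$, the derivatives of $\Psi$ of order at most $3$ are uniformly bounded. The same therefore holds for the coefficients of $\overline\partial_aQ$ and for their first derivatives in $z$.

Let $k\geq m(2M+1)+2n+2$ be an integer. The formula of Berndtsson and Andersson \cite[Theorem 1]{BA}, with the weight $\Psi^{k+n}$, expresses $F(z)$ as a constant multiple of $\int_{\{s>s_0\}}F\,\Psi^k(\overline\partial_aQ)^n$ plus integrals over $\{s=s_0\}$. For fixed $z$, the integrands of the latter are products of bounded forms by $F\,\Psi^{k+n-l}(\overline\partial_aQ)^l$ with $l<n$. They are $O(s_0^{k-M-1-2n})$ and disappear as $s_0\to0$. We get
\[
F(z)=\int_DF(a)L(a,z)\,\d\nu(a),\qquad|L|+\|\d_zL\|_a\leqs(1+\|z-a\|_a)^{1-k},
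\]
with $L$ holomorphic in $z$ near $\overline D$.

By \eqref{primitive}, the representation holds with $\psi_a(z)=\frac1s\int_0^1L(a,uz)\,\d u$. From \eqref{temper} we have $\frac{1-u}s\leqs1+\|uz-a\|_a$. Since $\|z-uz\|_a\leqs\frac{1-u}s$, it follows that
\[
1+\|uz-a\|_a\geqs1+\|z-a\|_a+\frac{1-u}s .
\]
Integrating in $u$ gives \eqref{criterion}.
\end{proof}

\section{About $w$, $S_j$ and $e$}\label{sizes}

In this section and the next one, $f\in\ch p$ is fixed and nonzero, and the molecules $\phi_a$, $\psi_a$ have order $M=9A+2\kappa+4$.

\subsection{The weight $w$ dominates $c_f$}

\begin{definition}
Put $k_\beta(a,z)=q(a,z)^\beta(1+\frac st)^{\frac12}$. A positive function $\omega$ on $]0,1]\times bD$ is a {\em weight of exponent $\beta$} if $\omega(a)\leqs k_\beta(a,z)\,\omega(z)$ for all $a$ and $z$.
\end{definition}

By \eqref{q}, $k_\beta(a,z)\leqs k_\beta(a,b)k_\beta(b,z)$. So if $c\geq0$ is not identically zero, the maximal function of Peetre type $z\mapsto\sup_ac(a)/k_\beta(a,z)$ is, when finite, a weight of exponent $\beta$ which is $\geqs c$. The constants do not depend on $c$.

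\begin{lemma}\label{synthesis}
Let $\omega$ be a weight of exponent $\beta$ and let the holomorphic functions $\psi'_a$ satisfy \eqref{M1} with the exponent $\beta+\kappa+2$. Then
\begin{equation}\label{layer}
\int_{bD}\omega(a)\big(|\psi'_a(z)|+s|\nabla\psi'_a(z)|\big)\frac{\d\sigma(\eta)}{\sigma(B(\eta,s))}\leqs\omega(s,\xi)\Big(1+\frac ts\Big)^{-2}.
\end{equation}
If $|c|\leq\omega$, the integral $F=\int_Dc(a)\psi'_a\,\d\nu(a)$ converges locally uniformly in $D$ and $t(|F|+|\nabla F|)\leqs\omega$.
\end{lemma}

\begin{proof}
Inequality \eqref{layer} follows from \eqref{sum}, because $\omega(a)\leqs q(a,z)^\beta\omega(s,\xi)$. If we compare $\omega(a)$ with $\omega(z)$ instead, we get
\[
t\big(|F(z)|+|\nabla F(z)|\big)\leqs\omega(z)\int_0^1\frac ts\Big(1+\frac st\Big)^{\frac12}\Big(1+\frac ts\Big)^{-2}\frac{\d s}s\leqs\omega(z).\qedhere
\]
\end{proof}

We set
\[
w(z)=\sup_a\frac{|c_f(a)|}{k_A(a,z)},\qquad W(\xi)=\Big(\int_0^1w(t,\xi)^2\frac{\d t}t\Big)^{\frac12}.
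\]

\begin{fact}\label{factW}
We have $\|W\|_{L^p(bD)}\leqs\|f\|_{\ch p}$.
\end{fact}

\begin{proof}
For $k\geq0$, let $F_k(\xi)$ be the supremum of $|c_f(t,\xi)|$ for $2^{-k-2}\leq t\leq\min(1,2^{1-k})$. The mean value inequality gives $\sum_kF_k^2\leqs(\mathcal Af)^2+(\mathcal Nf)^2$.

Let $2^{-k-1}<s\leq2^{-k}$. We apply the mean value inequality to the plurisubharmonic function $|c_f/t|^{p_0}$ on a small ball of $\|\cdot\|_a$ around $a$. This ball has volume $\eqs s\,\sigma(B(\eta,s))$ and lies in $[\frac s2,2s]\times B(\eta,Cs)$. With \eqref{peetre}, we obtain $|c_f(a)|\leqs q(a,z)^{A-1}\mathcal MF_k(\xi)$ for every $z$. Therefore
\[
w(t,\xi)\leqs\sup_k\ \min\big(2^kt,(2^kt)^{-1}\big)^{\frac12}\mathcal MF_k(\xi),
\]
so $W^2\leqs\sum_k(\mathcal MF_k)^2$. We conclude with \eqref{FS} and \eqref{area}.
\end{proof}

In particular $w$ is a weight of exponent $A$, $s^Aw(a)$ is bounded, and $w(t,\xi)\leqs W(\xi)$ for all $t$.

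\subsection{The sequence $(S_j)$ dominates the partial sums of $f$}

Let $\eps>0$ be a small number, to be fixed in Section \ref{construction}, with $\eps^\alpha\leq\frac12$. The symbol $\leqs$ never hides a dependence on $\eps$. Constants which depend on $\eps$ are written $C_\eps$. For $j\geq0$ and $\iota\in\{0,1\}$ we put
\[
\Lambda_j^\iota=\{a,\ \eps^{6j+3\iota+3}<s\leq\eps^{6j+3\iota}\},\qquad f_j^\iota=\int_{\Lambda_0^\iota\cup\dots\cup\Lambda_j^\iota}c_f(a)\psi_a\,\d\nu(a),
\]
\[
r_j=\eps^{6j-3},\qquad t_j=\eps^{6j+6},\qquad\Theta_j(\xi,\eta)=\Big(1+\Big(\frac{\rho(\xi,\eta)}{r_j}\Big)^\alpha\Big)^{\frac1\alpha}.
\]
The layers $\Lambda^\iota_j$ form a partition of $D$. Since $\rho^\alpha$ is a distance, $\Theta_j(\xi,\eta)\leq\Theta_j(\xi,\zeta)\Theta_j(\zeta,\eta)$.

\begin{lemma}\label{majorant}
There are positive functions $b_j$ on $bD$, $j\geq0$, with $b_0$ constant, such that, setting $S_j=(b_0^2+\dots+b_j^2)^{\frac12}$ :
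\begin{enumerate}[(i)]
\item $b_j(\eta)\leq b_j(\xi)\,\Theta_j(\xi,\eta)^A$ for all $\xi,\eta\in bD$,
\item $w(s,\xi)\leq b_j(\xi)$ when $t_j\leq s\leq\eps^{6j}$,
\item $|f^\iota_j|\leq S_j$ on $bD$ for $\iota=0,1$,
\item $\|\sup_jS_j\|_{L^p(bD)}\leq C_\eps\|f\|_{\ch p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{synthesis}, $f^\iota=\lim_jf_j^\iota$ exists and $t(|f^\iota|+|\nabla f^\iota|)\leqs w$. At a point $(t,\xi')$ of $\Gamma(\xi)$ we have $\rho(\xi,\xi')\leqs t$, so $w(t,\xi')\eqs w(t,\xi)$. Thus $|f^\iota(0)|+\mathcal Af^\iota\leqs W$, and $\|\mathcal Nf^\iota\|_{L^p(bD)}\leqs\|f\|_{\ch p}$ by \eqref{area}.

Let $\rho(\xi,\zeta)<r_j$. We compare $f_j^\iota(\zeta)$ with $f^\iota(t_j,\xi)$. For $s\geq r_j$ we use \eqref{M2} and the gradient bound in \eqref{M1}, and for $s<r_j$ we use only the size of $\psi_a$. As in \eqref{layer},
\[
|f_j^\iota(\zeta)-f^\iota(t_j,\xi)|\leq C_\eps\int_0^1w(s,\xi)\min\Big(\frac{t_j}s,\frac s{t_j}\Big)^\alpha\frac{\d s}s\leq C_\eps W(\xi).
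\]
Put $H=\mathcal Nf^0+\mathcal Nf^1+C_\eps W$. We have shown that $H\geq|f_j^\iota(\zeta)|$ on $B(\zeta,r_j)$ and that $\|H\|_{L^p(bD)}\leq C_\eps\|f\|_{\ch p}$.

For $l\in\mathbb Z$, consider the pairs $(j,\zeta)$ such that $\max_\iota|f_j^\iota(\zeta)|>2^l$. Taking $j=0,1,\dots$ in turn, select a maximal set of such pairs whose balls $B(\zeta,r_j)$ are disjoint from each other and from those already selected. Call $\mathcal F_l$ the resulting family. Its balls are disjoint and contained in $\{H>2^l\}$. We put
\[
\beta_j(\xi)^2=w(\eps^{6j},\xi)^2+\sum_{l\in\mathbb Z}\ \sum_{\zeta\,:\,(j,\zeta)\in\mathcal F_l}4^l\,\Theta_j(\xi,\zeta)^{-2A}.
\]
By \eqref{peetre}, $\Theta_j(\cdot,\zeta)^{-A}\leqs\mathcal M\mathbf 1_{B(\zeta,r_j)}$. Since $\sum_l4^l\mathbf 1_{\{H>2^l\}}\leqs H^2$, inequality \eqref{FS} yields
\[
\Big\|\Big(\sum_j\beta_j^2\Big)^{\frac12}\Big\|_{L^p(bD)}\leq C_\eps\|f\|_{\ch p}.
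\]
If $2^l<|f_j^\iota(\xi)|\leq2^{l+1}$, then $B(\xi,r_j)$ meets a ball $B(\zeta,r_i)$ with $(i,\zeta)\in\mathcal F_l$ and $i\leq j$, and then $\beta_i(\xi)\geqs2^l$. As $w$ is a weight, we see that the $\beta_j$ satisfy (i)--(iv) up to factors $C_\eps$. It remains to set $b_j(\xi)=C_\eps\sup_\eta\beta_j(\eta)\Theta_j(\xi,\eta)^{-A}$ for $j\geq1$ and $b_0=C_\eps\sup\beta_0$. These functions satisfy (i) exactly and are comparable to the $\beta_j$.
\end{proof}

The increments of $g$ and $h$ at stage $j$ will have sizes $u_j$ and $v_j$, and $o_j$ will bound their relative oscillation, where
\[
\mu_j=\frac{b_j}{S_j}\leq1,\qquad u_j=\mu_jS_j^\theta,\qquad v_j=\mu_jS_j^{1-\theta},\qquad o_j=\sum_{i=0}^j2^{i-j}\mu_i\leq2 .
\]
The functions $S_i$, $i\leq j$, satisfy the same inequality (i) as $b_j$, and $u_j,v_j,o_j$ satisfy it with the exponent $2A$. Consequently, if $y$ is $u_j$, $v_j$ or $o_j$, if $s\leq\eps r_j$ and if $x=\rho(\xi,\eta)/s$, then
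\begin{equation}\label{regular}
y(\eta)\leqs y(\xi)(1+x)^{2A},\qquad|y(\eta)-y(\xi)|\leqs\eps^\alpha y(\xi)(1+x)^{2A}.
\end{equation}

\begin{fact}\label{summation}
For $0<\beta\leq2$ we have
$S_j^\beta\leq\sum_{i\leq j}S_i^\beta\mu_i^2\leq\sum_{i\leq j}S_i^\beta o_i^2\leq\frac{16}\beta S_j^\beta$.
\end{fact}

\begin{proof}
The first two inequalities hold because $S_i^{\beta-2}\geq S_j^{\beta-2}$ and $\mu_i\leq o_i$. Put $S_l=0$ for $l<0$. By concavity, $S_l^\beta\mu_l^2\leq\frac2\beta(S_l^\beta-S_{l-1}^\beta)$. As $\mu_l\leq1$, it follows that $S_i^\beta\mu_l^2\leq\frac2\beta(S_i^\beta-S_{l-1}^\beta)$ for $l\leq i$. Since $o_i^2\leq2\sum_{k\leq i}2^{-k}\mu_{i-k}^2$, we get
\[
\sum_{i\leq j}S_i^\beta o_i^2\leq\frac4\beta\sum_{k\geq0}2^{-k}\sum_{i\leq j}\big(S_i^\beta-S^\beta_{i-k-1}\big)\leq\frac4\beta\sum_{k\geq0}2^{-k}(k+1)S_j^\beta.\qedhere
\]
\end{proof}

\subsection{The weight $e$ is summable over the scales}

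The errors will be measured by
\[
e(z)=\sup_{j\geq0}\ \sup_{a\in\Lambda_j^0\cup\Lambda_j^1}\frac{w(a)\,o_j(\eta)}{k_{4A+1}(a,z)} .
\]
This is a weight of exponent $4A+1$, with constants independent of $\eps$, and
\begin{equation}\label{ew}
w(a)\,o_j(\eta)\leqs e(a)\leqs w(a),\qquad a\in\Lambda_j^0\cup\Lambda_j^1 .
\end{equation}

\begin{fact}\label{facte}
For all $j$ and $\xi$ we have $\int_{t_j}^1e(t,\xi)\frac{\d t}t\leq C_\eps S_j(\xi)$.
\end{fact}

\begin{proof}
Let $t\geq t_j$ and $a\in\Lambda_i^0\cup\Lambda_i^1$. By \eqref{regular},
\[
\frac{w(a)\,o_i(\eta)}{k_{4A+1}(a,z)}\leqs w(s,\xi)\,o_i(\xi)\Big(1+\frac ts\Big)^{-A-1}\Big(1+\frac st\Big)^{-\frac12}.
\]
If $i\leq j$, this is at most $C_\eps b_i(\xi)o_i(\xi)\min(t/t_i,t_i/t)^{\frac12}$. If $i>j$, then $s\leq t_j$ and $w(s,\xi)\leqs b_j(\xi)(t_j/s)^A$, so it is $\leqs b_j(\xi)\,t_j/t$. The integral is thus at most $C_\eps(b_j+\sum_{i\leq j}S_i\mu_io_i)$, and we apply Fact \ref{summation} with $\beta=1$.
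\end{proof}

\section{Proof of Theorem \ref{approx}}\label{construction}

The case $f=0$ is trivial. Otherwise we put
\[
\mathcal C=\{\varphi\in\mathcal O(D),\ |c_\varphi|\leq e\}.
\]
This set is convex, closed and contains $0$. It is compact by \eqref{primitive} and Montel's theorem. We fix $\varphi\in\mathcal C$ and write $c=c_f+c_\varphi$. Then $|c|\leqs w$, and Lemma \ref{representation} gives $f+\varphi=\int_Dc(a)\psi_a\,\d\nu(a)$.

\begin{definition}
Let $y$ be a positive function on $bD$. A map $F\in C^1(\overline D)$ has {\em variation at most $y$ at scale $r$} if, for all $t,\xi,\eta$ and with $x=\rho(\xi,\eta)/r$,
\[
r|\nabla F(t,\xi)|\leq y(\xi),\qquad|F(\xi)-F(\eta)|\leq y(\xi)\,x^\alpha(1+x)^{2A}.
\]
\end{definition}

Such a map has variation at most $\lambda^\alpha y$ at scale $\lambda r$ for every $\lambda\leq1$. Note that if $y$ is $u_j$ or $v_j$, if $r\leq\eps r_j$ and if $|F|\leq y$ on $bD$, then by \eqref{regular} the second inequality holds up to a constant whenever $x\geq1$.

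Fix $\iota\in\{0,1\}$ and put $\lambda_j=\eps^{6j+3\iota}$. We construct by successive moves two maps $g,h:\overline D\to\cc^{n+2}$, of class $C^1$ and holomorphic in $D$. They come with a field $J(\xi)$, $\xi\in bD$, of linear isometries from $\cc^n$ into $\cc^{n+2}$. Initially
\[
g=(b_0^\theta,0,0,\dots,0),\qquad h=(0,b_0^{1-\theta},0,\dots,0),
\]
and $J$ is the inclusion of the last $n$ coordinates. Stage $j\geq1$ consists of three moves, in this order :
\begin{itemize}
\item the enlargement of $g$, whose scale is $\eps^{-2}\lambda_j$,
\item the enlargement of $h$, whose scale is $\eps^{-1}\lambda_j$,
\item the division on $\Lambda_j^\iota$, which modifies $h$ and whose scale is $\eps^3\lambda_j$.
\end{itemize}
Stage $0$ consists only of the division on $\Lambda^\iota_0$. Let $j'$ and $j''$ be the last stages at which $g$ and $h$ have been enlarged, with $j'=j''=0$ at the start. We show that the following properties, which hold initially, are preserved by each move.
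\begin{enumerate}[(a)]
\item On $bD$, $K^{-1}S_{j'}^\theta\leq|g|\leq KS_{j'}^\theta$ and $K^{-1}S_{j''}^{1-\theta}\leq|h|\leq KS_{j''}^{1-\theta}$.
\item On $bD$, $|g\cdot h|\leq\frac14|g|\,|h|$.
\item Each increment of $g$ (resp.\ of $h$) made at stage $i$ has variation at most $K_1u_i$ (resp.\ $K_1v_i$) at the scale of its move.
\item The range of $J(\xi)$ is the orthogonal complement of $\{g(\xi),\overline{h(\xi)}\}$, and $|J(\xi)-J(\eta)|\leq K_2(\rho(\xi,\eta)/r)^\alpha$, where $r$ is the scale of the last move.
\end{enumerate}
The constants $K$, $K_1$, $K_2$, $\eps$ and a last small parameter $\tau>0$ are chosen in this order. They depend only on $D$ and the exponents. We write $\eps'$ for any quantity $C\eps^\alpha$ where $C$ may depend on $K,K_1,K_2$ but not on $\eps$. Only finitely many such quantities occur, so we may assume that they are all as small as we wish.

Suppose that the next move belongs to stage $j$. Let $s$ be its scale if it is an enlargement, and any number in $]\eps^3\lambda_j,\lambda_j]$ if it is the division. Then $s\leq\eps r_j$, so \eqref{regular} applies. The increments already made at stage $i\leq j$ have scales at least $\eps^{-\max(1,j-i)}s$, and $\eps^{\alpha\max(1,j-i)}\leq2\eps^\alpha2^{i-j}$. Summing (c) and using (a), we obtain :
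\begin{equation}\label{slow}
\text{at scale $s$, $g$ and $h$ have variation at most $\eps'o_j|g|$ and $\eps'o_j|h|$ respectively.}
\end{equation}

\subsection{Case of an enlargement}\label{enlarge}

We first enlarge $g$. For $\eta\in Z_s$, let $y_\eta$ be given by Lemma \ref{peaksum}, and put
\[
X_\eta=J(\eta)y_\eta,\qquad T_\eta=u_j(\eta)\,\frac{X_\eta\,\overline{h(\eta)}^{\,t}-\overline{h(\eta)}\,X_\eta^t}{|h(\eta)|^2},\qquad T=\sum_{\eta\in Z_s}\phi_{(s,\eta)}T_\eta .
\]
We add $\Delta=Th$ to $g$. Since $T$ is antisymmetric, $g\cdot h$ does not change.

By (d), $X_\eta\cdot h(\eta)=0$, so $T_\eta h(\eta)=u_j(\eta)X_\eta$, and $\langle X_\eta,g(\eta)\rangle=0$. With $x=\rho(\xi,\eta)/s$, we deduce from \eqref{slow}, \eqref{regular} and (d) that
\begin{align*}
|T_\eta h(\xi)-u_j(\eta)X_\eta|&\leq\eps'u_j(\xi)\,o_j(\xi)(1+x)^{6A+1},\\
|\langle u_j(\eta)X_\eta,g(\xi)\rangle|&\leq\eps'u_j(\xi)\,o_j(\xi)\,|g(\xi)|(1+x)^{4A+1},\\
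|u_j(\eta)X_\eta-u_j(\xi)J(\xi)y_\eta|&\leq\eps'u_j(\xi)(1+x)^{2A+1}.
\end{align*}
We multiply by $|\phi_{(s,\eta)}(\xi)|$ and sum with \eqref{sum}. The first and third lines give $|\Delta-u_jJP_s|\leq\eps'u_j$ on $bD$. Using Lemma \ref{peaksum}, and then the first two lines, we get on $bD$
\begin{equation}\label{kick}
|\Delta|\eqs u_j,\qquad|\langle\Delta,g\rangle|\leq\eps'u_jo_j|g| .
\end{equation}
The constants in the first estimate do not depend on $K,K_1,K_2$.

Let us check (c). By (a), $|T_\eta|\leqs K^2u_j(\xi)|h(\xi)|^{-1}(1+x)^{3A}$. So \eqref{M1}, \eqref{M2} and \eqref{sum} give, for $\rho(\xi,\xi')\leq s$,
\[
|T(z)|+s|\nabla T(z)|\leqs\frac{K^2u_j(\xi)}{|h(\xi)|}\Big(1+\frac ts\Big)^{-1},\qquad|T(\xi)-T(\xi')|\leqs\frac{K^2u_j(\xi)}{|h(\xi)|}\Big(\frac{\rho(\xi,\xi')}s\Big)^\alpha .
\]
By \eqref{slow}, $h$ has variation at most $|h|$ at scale $s$, and in particular $|h(z)|\leqs|h(\xi)|(1+\frac ts)$. By the product rule and \eqref{kick}, $\Delta$ has variation $\leqs K^2u_j$ at scale $s$. This determines $K_1\geq1$ in terms of $K$.

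To enlarge $h$, we exchange $g$ and $h$ and replace $u_j$ by $v_j$ and $J$ by the conjugate matrix $\overline J$, whose range is orthogonal to $h$ and $\overline g$. The product $g\cdot h$ is again unchanged, (c) holds, and the increment satisfies on $bD$
\begin{equation}\label{kickh}
|\Delta|\eqs v_j,\qquad|\langle\Delta,h\rangle|\leq\eps'v_jo_j|h| .
\end{equation}

\subsection{Case of the division}

Here $j'=j''=j$. On $bD$ we put
\[
\gamma=\frac{|h|^2\,\overline g-\overline{(g\cdot h)}\,h}{|g|^2|h|^2-|g\cdot h|^2}.
\]
Then $g\cdot\gamma=1$ and $\langle\gamma,h\rangle=0$, and $|\gamma|\leq2/|g|$ by (b). We add to $h$ the map
\[
\Delta=\tau\int_{\Lambda_j^\iota}c(a)\,\gamma(\eta)\,\psi_a\,\d\nu(a).
\]
By Lemma \ref{majorant} (ii) and (a), $|c(a)\gamma(\eta)|\leqs Kv_j(\eta)$. Moreover $\langle\gamma(\eta),h(\xi)\rangle=\langle\gamma(\eta),h(\xi)-h(\eta)\rangle$. Hence \eqref{M1}, \eqref{sum}, \eqref{regular} and \eqref{slow} give on $bD$
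\begin{equation}\label{div}
|\Delta|\leq C_\eps\tau v_j,\qquad|\langle\Delta,h\rangle|\leq C_\eps\tau v_jo_j|h| .
\end{equation}
In the same way, using also \eqref{M2}, $\Delta$ has variation at most $C_\eps\tau v_j$ at scale $\eps^3\lambda_j$. So (c) holds if $\tau$ is small.

The product $g\cdot h$ increases by
\[
g\cdot\Delta=\tau\int_{\Lambda^\iota_j}c(a)(\psi_a+\widetilde\psi_a)\,\d\nu(a),\qquad\widetilde\psi_a(z)=\big[(g(z)-g(\eta))\cdot\gamma(\eta)\big]\psi_a(z).
\]
From \eqref{slow}, and then from \eqref{regular} and (a),
\begin{align*}
|g(z)-g(\eta)|+s|\nabla g(z)|&\leq\eps'o_j(\xi)|g(\xi)|\,q(a,z)^{2A+1}\\
&\leq\eps'o_j(\eta)|g(\eta)|\,q(a,z)^{5A+1}.
\end{align*}
Therefore, for $a\in\Lambda^\iota_j$ and $z\in\overline D$,
\begin{equation}\label{error}
|\widetilde\psi_a(z)|+s|\nabla\widetilde\psi_a(z)|\leq\eps'o_j(\eta)\,q(a,z)^{-(4A+1)-\kappa-2}.
\end{equation}
No constant $C_\eps$ appears in this estimate.

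\subsection{Properties (a), (b) and (d) are preserved}

We expand $|g|^2$ increment by increment. By \eqref{kick}, property (a) at the earlier moves and Fact \ref{summation}, we have on $bD$
\[
\Big||g|^2-u_0^2-\sum_{i=1}^{j'}|\Delta_i|^2\Big|\leq\eps'\sum_{i\leq j'}S_i^{2\theta}\mu_io_i\leq\eps'S_{j'}^{2\theta},
\]
where $\Delta_i$ is the increment of $g$ at stage $i$. Also $u_0^2+\sum|\Delta_i|^2\eqs\sum_{i\leq j'}u_i^2\eqs S_{j'}^{2\theta}$, with constants independent of $K,K_1,K_2$. The same computation applies to $h$, with \eqref{kickh}. By \eqref{div} and Fact \ref{summation}, the divisions contribute at most $C_\eps\tau S_{j''}^{2-2\theta}$ to $|h|^2$. So (a) holds with a constant $K$ depending only on $D$ and the exponents, provided that $\eps$ and then $\tau$ are small.

Initially $g\cdot h=0$. After the division of stage $j$, and until the next division,
\begin{equation}\label{product}
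g\cdot h=\tau\int_{\Lambda_0^\iota\cup\dots\cup\Lambda_j^\iota}c(a)(\psi_a+\widetilde\psi_a)\,\d\nu(a).
\end{equation}
The term $c_f\psi_a$ contributes $\tau f_j^\iota$. For the terms $c_\varphi\psi_a$ and $c\,\widetilde\psi_a$ we use $|c_\varphi|\leq e$, \eqref{ew} and \eqref{error}, and we apply \eqref{layer} to the weight $e$. With Lemma \ref{majorant} (iii) and Fact \ref{facte}, this gives
\[
|g(\xi)\cdot h(\xi)|\leqs\tau|f_j^\iota(\xi)|+\tau\int_{t_j}^1e(s,\xi)\frac{\d s}s\leq C_\eps\tau S_j(\xi).
\]
During the same period $|g|\,|h|\geq K^{-2}S_j$ by (a). So (b) holds if $\tau$ is small.

It remains to update $J$. Suppose that the move changes $g$ into $g'=g+\Delta$. The case of a move which changes $h$ is the same after exchanging $g$ and $\overline h$. By \eqref{kick} (or \eqref{kickh}, \eqref{div}) and (a), we have $\Re\langle g,g'\rangle\geq-\frac14|g|\,|g'|$ on $bD$. Let $Y$ and $Y'$ be the normalized orthogonal projections of $g$ and $g'$ on the hyperplane orthogonal to $\overline h$. Property (b), before and after the move, gives $\Re\langle Y,Y'\rangle\geq-\frac13$. Put
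\[
UX=X-\frac{\langle X,Y+Y'\rangle}{1+\langle Y,Y'\rangle}\,(Y+Y').
\]
This map is the identity on the hyperplane orthogonal to $Y+Y'$, and it multiplies $Y+Y'$ by $-\frac{1+\langle Y',Y\rangle}{1+\langle Y,Y'\rangle}$. So it is unitary. It fixes $\overline h$ and sends $Y$ to $-Y'$. We replace $J$ by $UJ$, which has the required range.

At the scale $r$ of the move, each $F\in\{g,g',h\}$ has variation at most $C(K,K_1)|F|$, by \eqref{slow}, (c) and (a). So the unit vectors $F/|F|$ change by at most $C(K,K_1)(\rho(\xi,\eta)/r)^\alpha$ between $\xi$ and $\eta$, and the same is true of $U$. As the previous move has scale at least $r/\eps$,
\[
|(UJ)(\xi)-(UJ)(\eta)|\leq\big(C(K,K_1)+\eps^\alpha K_2\big)\big(\rho(\xi,\eta)/r\big)^\alpha .
\]
Thus (d) holds with $K_2=2C(K,K_1)$, and the induction is complete.

\subsection{The map $E$}

We carry out the construction for $\iota=0$ and for $\iota=1$. This defines $\widetilde\psi_a$ for every $a\in D$, and we put
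\[
E(\varphi)=-\int_Dc(a)\,\widetilde\psi_a\,\d\nu(a).
\]
By \eqref{error}, \eqref{ew} and Lemma \ref{synthesis} applied to the weight $e$, we have $|c_{E(\varphi)}|\leq\eps'e\leq e$. So $E$ maps $\mathcal C$ into itself.

The functions $b_j$, the molecules and the vectors $y_\eta$ do not depend on $\varphi$. Each move is given by explicit formulas, whose denominators are bounded from below independently of $\varphi$, and it involves $\varphi$ only on a compact subset of $D$. So after any finite number of moves, $g$, $h$ and $J$ depend continuously on $\varphi$ for the uniform norms, and so does the integral of $c\,\widetilde\psi_a$ over any layer. By the proof of Lemma \ref{synthesis}, the sum over the layers converges locally uniformly in $D$, uniformly in $\varphi\in\mathcal C$. Hence $E$ is continuous.

Let $g_j^\iota$ and $h^\iota_j$ be the maps obtained at the end of stage $j$. Since $\theta p_1=(1-\theta)p_2=p$, property (a) and Lemma \ref{majorant} (iv) bound their norms in $L^{p_1}(bD)$ and $L^{p_2}(bD)$. They are continuous on $\overline D$, so by subharmonicity
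\[
\|g_j^\iota\|_{\ch{p_1}}\leq C_\eps\|f\|^\theta_{\ch p},\qquad\|h_j^\iota\|_{\ch{p_2}}\leq C_\eps\|f\|^{1-\theta}_{\ch p}.
\]
A subsequence converges locally uniformly to maps $g^\iota$, $h^\iota$ with the same bounds. Letting $j\to\infty$ in \eqref{product}, we obtain
\[
g^0\cdot h^0+g^1\cdot h^1=\tau\big(f+\varphi-E(\varphi)\big).
\]
The maps $g=(g^0,g^1)$ and $h=\tau^{-1}(h^0,h^1)$ have $2n+4$ components and satisfy the conclusion of Theorem \ref{approx}.\qed

\section{Proof of Theorem \ref{lower}}\label{S-lower}

Let $k=\lfloor\frac{n-1}2\rfloor$. We construct $f$ which requires at least $\frac k2\geq\frac{n-2}4$ products. If $k\leq2$, any nonzero function will do, so we assume $k\geq3$. Put $\beta=\frac{n+1}2+\frac14$.

We apply Lemma \ref{peaksum} in $\bb_k$, where $t=1-|z|$, with $M\geq2\kappa+\beta+1$. By \eqref{sum}, the maps $P_s:\overline{\bb_k}\to\cc^k$ satisfy $|P_s|+s|\nabla P_s|\leqs(1+\frac ts)^{-\beta-1}$. In particular there is $c_0>0$ such that $|P_s|\geqs1$ on the sphere $\{t=c_0s\}$. For a small $\delta>0$ we put
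\[
F=\sum_{j\geq1}\delta^{-j\beta}P_{\delta^j}.
\]
Then $|F|\leqs t^{-\beta}$. On the sphere $\Sigma_j=\{t=c_0\delta^j\}$, the term of index $j$ is $\geqs\delta^{-j\beta}$, while the sum of the other terms is $\leqs(\delta^\beta+\delta)\delta^{-j\beta}$. So if $\delta$ is small, $|F|\geqs t^{-\beta}$ on every $\Sigma_j$.

We write the points of $\cc^n$ as $(z,\zeta)\in\cc^k\times\cc^{n-k}$, and we set
\[
f(z,\zeta)=\sum_{i=1}^k\zeta_iF_i(z).
\]
On the unit sphere, the dilates of $f$ are $\leqs(1-|z|)^{\frac12-\beta}$. The image of the area measure under $(z,\zeta)\mapsto z$ is a multiple of $(1-|z|^2)^{n-k-1}\d V$. Since $\beta<n-k+\frac12$, $f$ belongs to $\hp1(\bb_n)$.

Suppose that $f=\sum_{l=1}^Ng_lh_l$ with $g_l,h_l\in\hp2(\bb_n)$, and let $\Phi=(g_1,\dots,g_N,h_1,\dots,h_N)$. We have $|\Phi(z,\zeta)|\leq C(1-|z|^2-|\zeta|^2)^{-\frac n2}$. Cauchy's inequality on discs of radius $\frac12\sqrt t$ gives $|\partial_\zeta\Phi(z,0)|\leq Ct^{-\frac{n+1}2}$. Therefore
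\[
|F(z)|=|\partial_\zeta f(z,0)|\leq C|\Phi(z,0)|\,t^{-\frac{n+1}2},
\]
and the minimum of $|\Phi(\cdot,0)|$ on $\Sigma_j$ tends to $+\infty$. So for $j$ large, the analytic set $\{z\in\bb_k,\ \Phi(z,0)=\Phi(0,0)\}$ does not meet $\Sigma_j$. Its part inside $\Sigma_j$ is then a compact analytic set, hence a finite one. But it contains $0$ and is defined by $2N$ equations, so its dimension at $0$ is at least $k-2N$. Thus $2N\geq k$.\qed

\end{document}
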